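\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ve}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[Rational points on Mukai fourfolds]{Counting rational points on
Mukai fourfolds of genus nine}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G35 (11G50, 11N37, 14G05, 14J45)}

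\begin{document}

\begin{abstract}
We determine the order of magnitude of the number of rational points of bounded
height, outside a thin set, on a general Mukai fourfold of genus $9$ over $\QQ$.
It agrees with Manin's conjecture.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\Sigma\subset\PP^{13}$ be the Grassmannian of Lagrangian subspaces of
$\QQ^6$, for the standard symplectic form $\omega$. By a \emph{Mukai fourfold
of genus $9$} over $\QQ$ we mean a smooth linear section
\[
X=\Sigma\cap\{\alpha=\beta=0\},
\]
where $\alpha,\beta$ are primitive $3$-forms on $\QQ^6$. This is a Fano variety of
Picard rank $1$, index $2$ and degree $16$. Mukai showed that over
$\overline\QQ$ every Fano fourfold with these invariants arises in this way
(see \cite{KP}). The rational points lying on a $\QQ$-line of $X$ form a thin
set $Z$. We study
\[
N(B)=\#\{x\in X(\QQ)\setminus Z: H(x)\leq B\},
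\]
where $H$ is the Euclidean height on $\PP^{13}(\QQ)$. When
$X(\QQ)\neq\varnothing$, Manin's conjecture \cite{FMT,Peyre} predicts that
the number of points of height at most $B$ outside a suitable thin set is
asymptotic to $cB^2$, with $c>0$.

For Fano varieties of Picard rank $1$, the conjecture is known mainly in two
situations. The circle method treats complete intersections of large dimension
\cite{Birch}. Harmonic analysis and ergodic theory treat varieties with a large
group action \cite{FMT,GO}, such as $\Sigma$ itself. Neither applies to a general
$X$, which has finite automorphism group \cite{DM}. Nor is a rational
parametrisation expected. Kuznetsov and Prokhorov \cite{KP} prove that Mukai
varieties of genus $7$ to $10$ and dimension at least $4$ are rational as soon as
they have a rational point, with the single exception of the fourfolds considered
here, which they expect to be irrational over $\QQ$ in general. We know of no
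earlier work on $N(B)$.

We say that $X$ is \emph{general} if it satisfies the following three conditions.
\begin{itemize}
\item[(G1)] There is a decomposition $\overline\QQ^6=V_1\oplus V_2\oplus V_3$
into orthogonal symplectic planes, permuted transitively by the Galois group,
such that $\alpha,\beta\in V_1^*\otimes V_2^*\otimes V_3^*$.
\end{itemize}
Then $s\alpha+t\beta$ is a $2\times2\times2$ cube. As in \cite{Bhargava}, it
determines a binary quadratic form on each $V_a$, and the three forms have the same
discriminant, a binary quartic form $f(s,t)$. Their coefficients are linear in
$\lambda=(s^2,2st,t^2)$. Regarding $\lambda$ as a free variable, the three
discriminants define conics $\Gamma_1,\Gamma_2,\Gamma_3\subset\PP^2$.
\begin{itemize}
\item[(G2)] The conics $\Gamma_1,\Gamma_2,\Gamma_3$ are smooth and distinct.
\item[(G3)] The form $f$ is separable and has no zero in $\PP^1(\QQ)$.
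\end{itemize}
These conditions hold for all $(\alpha,\beta)$ outside a thin subset of $\QQ^{28}$,
by Lemma~\ref{l:general}.

\begin{theorem}\label{t:main}
Let $X$ be a general Mukai fourfold of genus $9$ over $\QQ$ that has a rational
point. Then
\[
B^2\ll_X N(B)\ll_X B^2
\]
for all sufficiently large $B$. The lower bound remains true, with a different
constant, after any further thin set has been removed.
\end{theorem}

The closest earlier results concern surfaces. Browning and Sofos \cite{BS} found
the order of magnitude for quartic del Pezzo surfaces containing a conic, and
Ch\^atelet surfaces are treated by la Bret\`eche and Tenenbaum \cite{BT2} and by
Woo \cite{Woo}. Those surfaces are conic bundles over $\PP^1$.

The fourfold $X$ has no fibration, but a $\PP^2$-bundle over it does. A point
$x\in X(\QQ)$ determines a primitive lattice $\Lambda_x\subset\ZZ^6$ of rank $3$
and determinant $H(x)$. If $H(x)\leq B$, this lattice contains a vector $v\neq 0$
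with $|v|\ll B^{1/3}$. There are $O(B^2)$ such vectors, and for each of them the
points $x$ with $v\in\Lambda_x$ form a conic $C_v$. Its discriminant is a quartic
form $\Delta(v)$ in six variables. Thus both bounds depend on sums of the shape
\begin{equation}\label{e:sum}
\sum_{|v|\leq T}\ \sum_{q\mid\Delta(v)}\chi_q(v),
\end{equation}
where $\chi_p(v)=\pm1$ records whether the two components of $C_v$ modulo $p$
are defined over $\FF_p$. For the upper bound we use the estimate for conics
in \cite{BS}, together with a sieve argument of the kind developed by Shiu
\cite{Shiu} and by Nair and Tenenbaum \cite{NT}.

For the lower bound we must evaluate \eqref{e:sum}, which involves moduli as large
as $T^2$. For binary forms such moduli are reached by counting points in planar
lattices. We use two other devices. First, a Lagrangian subspace is its own
annihilator, and this makes $\chi_q$ an eigenfunction of the Fourier transform.
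Poisson summation then handles all moduli slightly smaller than $T^2$. The
remaining moduli are treated by the method of Hooley \cite{Hooley}, which requires
us to know that $\Delta(v)$ rarely has a divisor close to $T^2$. The Fourier
transform says nothing about this untwisted question. Our second device is the
identity $\Delta=Q_2^2-Q_1Q_3$, for certain quadratic forms $Q_i$. We show that
the map $v\mapsto(Q_1,Q_2,Q_3)$ has bounded multiplicity in mean square. Hence a
property that is rare among all integers is also rare among the values of $\Delta$.

\begin{remark}
We do not obtain an asymptotic formula. That would require information on the conics
$C_v$ with $|v|\asymp B^{1/3}$, which have a bounded number of relevant points on
average. The proof also shows that $X(\QQ)$ has $O(B^2\log B)$ points of height at
most $B$ when nothing is removed; see \eqref{e:typeII}.
\end{remark}

\section{Preliminary results}

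Implied constants may depend on $X$ and on $\ve>0$. We write $|\cdot|$ for the
Euclidean norm and $x\sim T$ for $T/2<x\leq T$. We fix a large constant $p_0$,
depending on $X$.

\subsection{The conic bundle}

For $v\neq0$, the Lagrangian subspaces containing $v$ form a smooth quadric
threefold. It spans the $5$-dimensional space $L_v$ of vectors $v\wedge\eta$, where
$\eta\in\bigwedge^2(v^\perp/v)$ is annihilated by $\omega$, and it is defined by the
Pfaffian $\Phi_v(v\wedge\eta)=\operatorname{Pf}(\eta)$. Let $M_v\subset L_v$ be the
common kernel of $\alpha$ and $\beta$. Then $C_v$ is the zero locus of $\Phi_v$ in
$\PP(M_v)$. It is a conic unless $v$ lies on the subscheme $Y\subset\PP^5$ where
$\alpha|_{L_v}$ and $\beta|_{L_v}$ are dependent.

Let $q_\alpha(v)$ be the value at $\alpha|_{L_v}$ of the form dual to $\Phi_v$. This
is regular and homogeneous of degree $2$ in $v\ne0$, so it is a quadratic form. Put
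\[
q_{s\alpha+t\beta}=s^2Q_1+2stQ_2+t^2Q_3,\quad \bQ=(Q_1,Q_2,Q_3),\quad
\Delta=Q_2^2-Q_1Q_3.
\]
We scale so that everything is integral, and we write $J(\lambda)$ for the matrix of
$\sum\lambda_iQ_i$. The space $M_v$ is the orthogonal complement of two vectors with
Gram matrix
$\left(\begin{smallmatrix}Q_1&Q_2\\Q_2&Q_3\end{smallmatrix}\right)$. Hence, away
from $Y$, the conic $C_v$ has the same corank as this matrix.

Suppose that $\alpha$ is a cube, as in (G1). Changing sign on one $V_a$ sends
$\alpha$ to $-\alpha$, so the $V_a$ are orthogonal for $q_\alpha$. For $v\in V_1$ we
have $v^\perp/v=V_2\oplus V_3$, and $q_\alpha(v)$ is a constant multiple of
$\det\alpha(v,\cdot,\cdot)$. Thus $q_\alpha$ is the orthogonal sum of the three binary
forms of the cube, up to constants. In particular $\det J(\lambda)=0$ is the union
of the conics $\Gamma_a$. Any two of them meet transversally in the four
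\emph{base points} $(s^2:2st:t^2)$ with $f(s,t)=0$.

\begin{lemma}\label{l:general}
Conditions \textup{(G1)--(G3)} hold for all $(\alpha,\beta)\in\QQ^{28}$ outside a
thin set.
\end{lemma}

\begin{proof}
For the pencil of cubes with slices
$\left(\begin{smallmatrix}as&dt\\ct&bs\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}bt&cs\\ds&at\end{smallmatrix}\right)$, the conic
$\Gamma_1$ is
\[
(a^2+b^2-c^2-d^2)^2\lambda_2^2=16(ab\lambda_1-cd\lambda_3)(ab\lambda_3-cd\lambda_1).
\]
The other two are obtained by permuting $b,c,d$. So (G2) and the separability of
$f$ hold for a dense open set of pairs of cubes. For such a pair the decomposition is
unique up to order, since $V_a$ is spanned by the kernels of $J(\lambda)$ at general
points of $\Gamma_a$. The variety of pairs $(\alpha,\beta)$ with an ordered
decomposition is geometrically irreducible of dimension $21-9+16=28$. It is
therefore generically finite and dominant over $\mathbb{A}^{28}$. Since the
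discriminant of a cube is absolutely irreducible, Hilbert's irreducibility theorem
completes the proof.
\end{proof}

From now on $X$ is general.

\begin{lemma}\label{l:geometry}
The scheme $Y$ is geometrically a disjoint union of four smooth conics, and
$Y(\QQ)=\varnothing$. The form $\Delta$ is absolutely irreducible. Its singular locus
and the locus $\bQ=0$ have codimension at least $3$ in $\PP^5$.
\end{lemma}

\begin{proof}
If $J(\lambda)v=0$ with $\lambda\neq0$, then either $v$ lies in some $V_a$ or
$\lambda$ is a base point. So the critical locus of $\bQ$ consists of three lines and
four disjoint planes in $\PP^5$. This proves the last assertion. It also proves the
second, since two components of $\Delta=0$ would meet in codimension $2$.

If $s\alpha+t\beta$ vanishes on $L_v$, then the gradient of $q_{s\alpha+t\beta}$
vanishes at $v$. As $f$ is separable, the latter condition defines the reduced union
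of four planes in $\PP^1\times\PP^5$, one above each zero of $f$. At such a zero the
cube is degenerate and none of its three forms vanishes. In suitable symplectic
coordinates it is therefore
\[
dx_1\wedge dy_2\wedge dy_3+dy_1\wedge dx_2\wedge dy_3+dy_1\wedge dy_2\wedge dx_3,
\]
and the plane is $y=0$. On the Lagrangian $y=Mx$ this form takes the value
$\operatorname{tr}\operatorname{adj}M$. If the Lagrangian contains $(x,0)$, then
$\operatorname{adj}M$ is a multiple of $xx^{\mathrm t}$. So $Y$ is cut out in the
plane by $x_1^2+x_2^2+x_3^2=0$. There are no rational points, by (G3).
\end{proof}

These four conics are well known; see \cite{IR,Han}.

Let $v\in\ZZ^6$ be primitive, and now regard $L_v$ and $M_v$ as lattices. The group
$\mathrm{Sp}_6(\ZZ)$ is transitive on primitive vectors and $\mathrm U(3)$ is
transitive on spheres. Hence $\Phi_v$ is unimodular on $L_v$ up to a fixed power of
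$2$, we have $\det L_v\asymp|v|^5$, and the eigenvalues of $|v|^2\Phi_v$ have
absolute value $\asymp1$. Let $e(v)$ and $\vartheta(v)$ be the content and the
Euclidean norm of $\alpha\wedge\beta$ on $L_v$. Put
\[
E(v)=e(v)/\vartheta(v),\qquad D(v)=\gcd(Q_1(v),Q_2(v),Q_3(v)).
\]
Then
\begin{equation}\label{e:covol}
\det M_v\asymp|v|^5/E(v),\qquad \det M_v\gg|v|^{c_0},
\end{equation}
for some $c_0>0$. The second estimate holds because $\QQ v$ is the set of $w$ such
that $w\wedge M_v=0$.

The forms induced on two mutually orthogonal, complementary primitive sublattices of
a unimodular lattice have isomorphic cokernels. So, up to signs and bounded powers of
$2$, the form $\Phi_v|_{M_v}$ has determinant $\Delta(v)/e(v)^2$, and the greatest
common divisor of its $2\times2$ minors divides $D(v)$. In particular
$e(v)\ll|v|^2$ if $\Delta(v)\neq0$. The same comparison of minors over $\RR$ shows
that the absolute values $\mu_1\geq\mu_2\geq\mu_3$ of the eigenvalues of
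$|v|^2\Phi_v$ on $M_v\otimes\RR$ satisfy
\begin{equation}\label{e:eigen}
\mu_1\asymp1,\qquad \mu_2\gg|\bQ(v)|/|v|^2,\qquad \mu_2\mu_3\gg|\Delta(v)|/|v|^4.
\end{equation}
For any $v\neq0$ with content $g$, we put $e^*(v)=g\,e(v/g)$.

\begin{lemma}\label{l:E}
The number of primitive $v$ with $|v|\sim T$ and $E(v)>R$ is
$O(T^{6+\ve}(R^{-3}+T^{-3}))$. Moreover,
\[
\sum_{|v|\leq T,\ \Delta(v)\neq0}e^*(v)^{5/4}\ll T^6.
\]
\end{lemma}

\begin{proof}
Up to a bounded factor, $1/E(v)$ is the product over all places of the distance from
$v$ to $Y$. Choose $n$ general coordinate systems. In each, the smooth curve $Y$
satisfies equations $\phi_i(v_0,v_1,v_i)=0$ for $2\leq i\leq5$, and the
$\partial\phi_i/\partial v_i$ are non-zero on $Y$ outside a finite set. These $n$
finite sets are disjoint. Hence, for each $v$, there is a system in which the places
where $v$ is close to the finite set contribute $O(E(v)^{1/n})$ to $E(v)$. This is
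$O(T^\ve)$ for large $n$.

Let $d/\delta$ be the contribution of the other places, with $d$ an integer and
$\delta\leq1$ dyadic. There are $O(T^2)$ vectors at which all the $\phi_i$ vanish.
If $\phi_i(v)\ne0$, choose $v_0,v_1,v_i$ in $O(T^3)$ ways, and then the divisor $d$
of $\phi_i(v)$ in $O(T^\ve)$ ways. Each of the other three coordinates lies in
$O(T^\ve)$ classes modulo $d$ and in $O(1)$ intervals of length $O(\delta T)$. This
gives the first estimate.

For the second we may assume that $v$ is primitive. The first estimate handles
$T^{1/2}<e(v)\ll T^2$. For $d\leq T^{1/2}$ there are $O(T^6d^{-4+\ve})$ vectors with
$d\mid e(v)$, since $Y$ is smooth.
\end{proof}

\subsection{A self-dual function}

Let $p>p_0$. The Lefschetz hyperplane theorem and Deligne's bound give
$\#X(\FF_p)=p^4+p^3+a_pp^2+p+1$, with $a_p\ll1$. For $v\in\FF_p^6$ define
\[
\chi_p(v)=\frac{\#C_v(\FF_p)-p-1}{p}\quad(v\neq0),\qquad \chi_p(0)=a_pp.
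\]
This vanishes unless $\Delta(v)=0$. For $v\neq 0$ outside $Y$, it equals $1$ if $C_v$
is a pair of distinct lines over $\FF_p$, it equals $-1$ if $C_v$ is a pair of
conjugate lines, and it is $0$ otherwise. It is always $O(p)$. We put
$\chi_q=\prod_{p\mid q}\chi_p$ when $q$ is a product of distinct primes $p>p_0$.

\begin{lemma}\label{l:fourier}
We have
\[
\sum_{v\bmod q}\chi_q(v)\exp(2\pi i\,\omega(h,v)/q)=q^3\chi_q(h).
\]
\end{lemma}

\begin{proof}
Since $\chi_p$ is invariant under scaling, we may take $q=p$. Summing over the
Lagrangian subspaces $\ell\subset\FF_p^6$ that correspond to points of $X(\FF_p)$,
we have
\[
\sum_\ell\mathbf 1_\ell=p\chi_p+(p+1)(1+p^3\mathbf 1_{\{0\}}).
\]
The Fourier transform multiplies both $\mathbf 1_\ell$ and
$1+p^3\mathbf 1_{\{0\}}$ by $p^3$.
\end{proof}

Taking $h=0$, and using Lemma~\ref{l:geometry}, we obtain
\begin{equation}\label{e:means}
\int_{\ZZ_p^6}\chi_p(v)\,dv\ll p^{-2},\qquad
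\int_{p^2\mid\Delta(v)}(1+|\chi_p(v)|)\,dv\ll p^{-2}.
\end{equation}
Together with the Lang--Weil estimate, this shows that for each sign
\begin{equation}\label{e:signs}
\operatorname{vol}\{v\in\ZZ_p^6:\ p\,\|\,\Delta(v),\ \chi_p(v)=\pm1\}
=\frac1{2p}+O(p^{-3/2}).
\end{equation}

\subsection{A mean value estimate for three quadratic forms}

The next result concerns three quadratic equations in twelve variables. For
comparison, the work of Kim and Yeon \cite{KY} on non-singular systems of $R$ quadrics
requires $4R+1$ variables.

\begin{lemma}\label{l:energy}
There are $O(T^6)$ pairs $v,v'\in\ZZ^6$ with $|v|,|v'|\leq T$ and $\bQ(v)=\bQ(v')$.
\end{lemma}

\begin{proof}
For $h\in\ZZ^6\setminus\{0\}$ let $K_h$ be the lattice of $k\in\ZZ^6$ such that
$k^{\mathrm t}J(\lambda)h=0$ for all $\lambda$, and put $d(h)=\det K_h$. We first
show that $K_h$ has rank $3$ and that
\begin{equation}\label{e:dsum}
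\sum_{0<|h|\leq H}d(h)^{-1}\ll H^3.
\end{equation}

By (G1), projection to $V_1$ identifies $\QQ^6$ with $F^2$ for a cubic field $F$. The
components $h_a\in V_a$ of $h$ are conjugate, so they are all non-zero. The map
$\lambda\mapsto J(\lambda)h_a$ has rank $2$. Its kernel is a point
$\kappa_a\in\Gamma_a$, and $h_a\mapsto\kappa_a$ is an isomorphism
$\PP(V_a)\to\Gamma_a$. If two of the $\kappa_a$ were equal, then by conjugation all
three would be the same rational base point, contrary to (G3). So $K_h$ has rank $3$.

Extend each place $w$ of $\QQ$ to $\overline\QQ$, and let $\delta_{ab,w}$ be the
$w$-adic projective distance between $\kappa_a$ and $\kappa_b$. The number $d(h)$ is
the height of the vector of $3\times3$ minors of $\lambda\mapsto J(\lambda)h$. The
minors with two rows from block $a$ and one from block $b$ have maximal size
$\asymp|h_a|_w^2|h_b|_w\delta_{ab,w}$. Those with one row from each block are
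$\ll|h_1|_w|h_2|_w|h_3|_w\max\delta_{ab,w}$, which is no larger than the greatest of
these. Thus
\begin{equation}\label{e:dlocal}
d(h)\asymp\prod_w\max_{a\neq b}|h_a|_w^2|h_b|_w\delta_{ab,w}.
\end{equation}
Put
\[
R_0=\prod_w\Big(\max_{a\neq b}\delta_{ab,w}\Big)^{-1},\qquad
R_1=\prod_w\Big(\min_{a\neq b}\delta_{ab,w}\Big)^{-1}.
\]
These depend only on the line $Fh$. In each such line choose an integral vector $h^0$
whose content ideal is bounded and whose three components have comparable size $H_0$.
Then $d(h^0)\asymp H_0^3/R_0$. If $|h|\leq H$, we have $h=\gamma h^0$, where $\gamma$
lies in a fixed fractional ideal and has conjugates $\gamma_a\ll H/H_0$.

Suppose that $|\gamma_1|_w\geq|\gamma_2|_w\geq|\gamma_3|_w$. By the triangle
inequality, the factor at $w$ in \eqref{e:dlocal}, divided by $|h^0|_w^3$, is then
\[
\gg|\gamma_1\gamma_2\gamma_3|_w\max\big\{\max\delta_{ab,w},\
|\gamma_1/\gamma_3|_w\min\delta_{ab,w}\big\}.
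\]
Write $H(\gamma)$ for the absolute height of $(\gamma_1:\gamma_2:\gamma_3)$. The
product formula gives
\[
d(h)^{-1}\ll H_0^{-3}\min\{R_0,R_1/H(\gamma)\}\ll
H_0^{-3}R_0R_1^\theta H(\gamma)^{-\theta}
\]
for $0<\theta<1$. The sum of $H(\gamma)^{-\theta}$ over $\gamma$ is
$O((H/H_0)^{3-\theta})$. Summing over dyadic $H_0$ and using H\"older's inequality, we
see that \eqref{e:dsum} will follow from
\begin{equation}\label{e:moments}
\sum_{|h^0|\asymp H_0}R_0^{21/20}\ll H_0^6,\qquad
\sum_{|h^0|\asymp H_0}R_1^{c}\ll H_0^6,
\end{equation}
for some $c>0$.

The locus on which two of the $\kappa_a$ coincide has codimension $2$. If $g_1,g_2$
are coprime forms of degree $n$ that vanish on it, then $R_1$ is bounded by a power of
$H_0^n\gcd(g_1,g_2)/\max|g_i|$, evaluated at $h^0$. It is also bounded by a power of
$H_0$. A large greatest common divisor has either a large prime factor or a divisor of
moderate size. Ekedahl's sieve \cite{Ekedahl} therefore shows that the proportion of
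$h^0$ with $R_1>R$ is $O(R^{-c'})$ for some $c'>0$. This proves the second estimate in
\eqref{e:moments}.

For the first, suppose that $R_0\sim R$, and let $d$ and $1/\delta$ be its finite and
infinite parts. Up to bounded factors $d$ is an integer, and $J(\lambda)h^0\equiv0$
modulo $d$ for one of $O(d^\ve)$ base points $\lambda$ modulo $d$. Moreover $h^0$ lies
in one of four sets of diameter $O(\delta)$ in the real threefold
$\PP^1(F\otimes\RR)$. Cover these by $O(1+H_0^6/R^3)$ balls whose radius is a small
multiple of $d/H_0^2$. The determinant of two vectors with the same $\lambda$, in the
same ball, is divisible by $d$ and has all its conjugates smaller than $d$, again up to
bounded factors. So it vanishes. Summing over $d$, we find that there are
$O(R^{1+\ve}(1+H_0^6/R^3))$ choices for $h^0$. This suffices when $R\leq H_0^{29/10}$.

In the remaining range $R\ll H_0^3$ and $d(h^0)\ll H_0^{1/10}$. There are $O(y^6)$
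primitive sublattices of $\ZZ^6$ of rank $3$ and determinant at most $y$
\cite{Schmidt}, so $K_{h^0}$ has $O(H_0^{3/5})$ possible values. The vectors
orthogonal to a given $3$-space for every $J(\lambda)$ span a space of dimension at
most $2$. Otherwise $\det J(\lambda)$ would have a cubic factor, contrary to (G2). So
this range contributes $O(H_0^{3/5+2+63/20})$, which is acceptable. This proves
\eqref{e:dsum}.

Now let $M(H,K)$ count the primitive $h$ and $k\in K_h$ with $|h|\leq H$ and
$|k|\leq K$. It is symmetric in $H$ and $K$. Let $\mu$ be the supremum of
$M(H,K)/(HK)^3$ for $1\leq H,K\leq2T$. If $K_h$ has first minimum $\lambda_1$, then it
has $O(K^3/d(h)+K^2/\lambda_1^2)$ primitive vectors of length at most $K$. The number
of primitive $h$ with $|h|\leq H$ and $\lambda_1\leq K_1$ is
$O(\min\{H^6,\mu H^3K_1^3\})$. For $H\leq K$, a sum over dyadic $K_1\leq K$ gives
\[
M(H,K)\ll H^3K^3+\mu^{2/3}H^4K^2\leq(1+\mu^{2/3})H^3K^3.
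\]
Hence $\mu\ll1$. The lemma follows on putting $h=v-v'$ and $k=v+v'$ and summing over
their contents. The pairs with $h=0$ or $k=0$ contribute $O(T^6)$.
\end{proof}

For any $g:\ZZ^3\to\RR$, Cauchy's inequality now yields
\begin{equation}\label{e:transfer}
\sum_{|v|\leq T}g(\bQ(v))\ll T^3\Big(\sum_{|\bm|\ll T^2}g(\bm)^2\Big)^{1/2}.
\end{equation}
Put $\operatorname{disc}\bm=m_2^2-m_1m_3$. The non-singular senary quadric
$\operatorname{disc}\bm=\operatorname{disc}\bm'$ has $O(T^8)$ integer points of size
$O(T^2)$. A second application of Cauchy's inequality shows that
\begin{equation}\label{e:transfer2}
\#\{|v|\leq T:\Delta(v)\in\mathcal N\}\ll T^5(\#\mathcal N)^{1/4}
\end{equation}
for any set $\mathcal N$ of integers. The same argument gives
$\sum\tau(\Delta(v))^k\ll_k T^6(\log T)^{O_k(1)}$, where the sum is over $|v|\leq T$
with $\Delta(v)\neq0$.

\subsection{Lines and conics}

A line on $\Sigma$ consists of the Lagrangians containing a fixed isotropic plane $W$.
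The lines in $C_v$ are the lines of $X$ for which $v\in W$.

\begin{lemma}\label{l:lines}
The set $Z$ is thin. The $\QQ$-line attached to $W$ has
$O(1+B^2/\det(W\cap\ZZ^6)^2)$ points of height at most $B$. There are $O(T^4)$ vectors
$|v|\leq T$ for which $C_v$ contains a $\QQ$-line.
\end{lemma}

\begin{proof}
The lines through a general point of $X$ are free, and they correspond to the base
points of a pencil of plane conics. So there are four of them (see also \cite{Han}).
A component of the variety of lines that covers $X$ has dimension $3$, and its pairs
$(v,W)$ dominate $\Delta=0$. If there were two such components, they would distinguish
the two lines of $C_v$. Then $\chi_p=1$ on a dense open subset of $\Delta=0$ for
infinitely many $p$, contrary to \eqref{e:signs}. Thus, outside a closed subset, $Z$
lies in the image of an irreducible cover of degree $4$.

The second assertion holds because the lattice $\bigwedge^2W\wedge W^\perp$ has
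determinant $\det(W\cap\ZZ^6)^2$. If $C_v$ contains a $\QQ$-line, then a comparison of
discriminants in $L_v$ shows that $s^2Q_1+2stQ_2+t^2Q_3$ is a fixed constant times the
square of a rational linear form. This leaves $O(T^2)$ values for $\bQ(v)$, and we
apply \eqref{e:transfer}.
\end{proof}

We take the following from Browning and Sofos \cite[\S2.3]{BS}, who refine an estimate
of Browning and Heath-Brown \cite{BHB}.

\begin{lemma}\label{l:conic}
Let $\Phi$ be an integral ternary quadratic form of determinant $\delta\ne0$, and let
$D_\Phi$ be the greatest common divisor of its $2\times2$ minors. The number of
primitive zeros with $|y_i|\leq B_i$ is
\[
\ll C_\Phi\big(1+(B_1B_2B_3)^{1/3}D_\Phi^{1/2}|\delta|^{-1/3}\big).
\]
Here $C_\Phi$ is a product over $p^\nu\,\|\,\delta$. The factor is $0$ if $p$ is odd,
$\nu=1$ and $\Phi$ is irreducible modulo $p$. It is $\nu+1$ otherwise.
\end{lemma}

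After passing to a reduced basis, this applies to any symmetric convex body, with its
volume in place of $B_1B_2B_3$. We recall also that $D_\Phi^3\mid\delta^2$.

\subsection{Hooley's $\Delta$-function with random signs}

Fix an even Schwartz function $\varpi\geq0$ of integral $1$, whose Fourier transform
has compact support. For a square-free $n$ and signs $\sigma_p=\pm1$, put
\[
\Xi(n,\sigma;u)=\sum_{q\mid n}\varpi(u-\log q)\prod_{p\mid q}\sigma_p,\qquad
\Xi(n,\sigma)=\sup_u|\Xi(n,\sigma;u)|.
\]
Let $\pi(n)=\prod_{p\mid n}(p^{-1}+Cp^{-3/2})$ for a constant $C>0$, let $P(n)$ be the
largest prime factor of $n$, and let $\EE$ denote the average over all signs. When the
signs come from a fixed character, the next estimate is due in sharper form to
la Bret\`eche and Tenenbaum \cite{BT1}, and to Sofos \cite{Sofos} over number fields.
We use the induction of Maier and Tenenbaum, for which see \cite{HT}.

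\begin{lemma}\label{l:hooley}
We have $\sum_{P(n)\leq y}\mu^2(n)\pi(n)\,\EE\,\Xi(n,\sigma)^2\ll(\log y)^{1+\ve}$.
\end{lemma}

\begin{proof}
Fix $k\geq3$ and put $I_j(n)=\int\Xi(n,\sigma;u)^{2j}du$. By the Plancherel--P\'olya
inequality, the sum over unit intervals of the suprema of the integrand is
$O(I_j(n))$. So it suffices to show that
\[
L(y)=\sum_{P(n)\leq y}\mu^2(n)\pi(n)\,\EE I_k(n)^{1/k}\ll(\log y)^{1+1/k}.
\]
Write $n=mp$ with $p=P(n)$. The average of $I_k(mp)$ over $\sigma_p$ is
$2I_k(m)+O(S(m,p))$, where
\[
S(m,p)=\sum_{0<j<k}\int\Xi(m,\sigma;u)^{2j}\,\Xi(m,\sigma;u-\log p)^{2k-2j}du.
\]
Chebyshev's estimate and H\"older's inequality give
\[
\sum_{\sqrt z<p\leq z}\pi(p)S(m,p)\ll\sum_{0<j<k}\frac{I_j(m)I_{k-j}(m)}{\log z}
\ll\frac{I_k(m)^{\frac{k-2}{k-1}}I_1(m)^{\frac k{k-1}}}{\log z}.
\]
We take $k$th roots and apply H\"older's inequality in $p$, and then in $m$ and
$\sigma$. Since $\EE I_1(m)\ll\tau(m)$, we obtain
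\[
L(y)\leq2^{1/k}\sum_{p\leq y}\pi(p)L(p)+
O\Big(1+\sum_z(\log z)^{\frac2{k-1}-\frac1k}L(z)^{\frac{k-2}{k-1}}\Big),
\]
where $z\geq 2$ runs over the numbers $y^{2^{-i}}$. Let $L^*$ be the supremum of
$L(z)(\log z)^{-1-1/k}$ for $2\leq z\leq y$. It follows that
\[
\frac{L(y)}{(\log y)^{1+1/k}}\leq\Big(\frac{2^{1/k}}{1+1/k}+o(1)\Big)L^*
+O\big(1+(L^*)^{\frac{k-2}{k-1}}\big)
\]
as $y\to\infty$. Since $2^{1/k}<1+1/k$, this forces $L^*$ to be bounded.
\end{proof}

\section{The lower bound}

Let $Z'\supset Z$ be a thin set. By \cite[Thm.~3.5.3]{Serre} there is a finite set $S$
of places, and a non-empty open set $U=\prod_{w\in S}U_w$ in $\prod_{w\in S}X(\QQ_w)$,
that does not meet $Z'$. We may assume that $S$ contains $\infty$ and all $p\leq p_0$.
In this section implied constants may depend on $U$.

For each $w\in S$ choose $v_w$ such that $\Delta(v_w)\neq0$ and $C_{v_w}(\QQ_w)$ meets
$U_w$, with $v_w$ primitive if $w$ is finite. We restrict $v$ to a class $v_0$ modulo
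$q_0$ that is close to $v_w$ at each finite $w\in S$. We also fix a non-zero smooth
weight $\phi\geq0$ supported near $v_\infty$. If $\phi(v/T)\neq0$, then $C_v(\QQ_w)$
meets $U_w$ in a set containing a ball of fixed radius. Moreover
$|\Delta(v)|=\Delta_0n(v)$, where $\Delta_0$ is constant and $n=n(v)\asymp T^4$ has no
prime factor in $S$. Define
\[
r(v)=\mu^2(n)\prod_{p\mid n}(1+\chi_p(v)).
\]
If $r(v)>0$, then $v$ is primitive and $C_v(\QQ)\neq\varnothing$, by the Hasse principle.
The main work of this section lies in the following result.

\begin{proposition}\label{p:r}
There is a constant $c>0$ such that
\[
\sum_{v\equiv v_0\,(q_0)}\phi(v/T)r(v)=(c+o(1))T^6\qquad(T\to\infty).
\]
\end{proposition}

We prove this in \S\S\ref{s:hyperbola}--\ref{s:small}, and deduce the lower bound in
\S\ref{s:points}. Throughout, $\cL=\log T$, and $q$ and $d$ denote square-free integers
with no prime factor in $S$.

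\subsection{The hyperbola method}\label{s:hyperbola}

Suppose that $n$ is square-free. Then $C_v$ fails to be soluble exactly at the primes
$p\mid n$ with $\chi_p(v)=-1$. Hilbert reciprocity gives $\chi_n(v)=1$, so that
$\chi_q(v)=\chi_{n/q}(v)$ for $q\mid n$. The function $\psi(u)=\int_u^\infty\varpi$
satisfies $\psi(u)+\psi(-u)=1$. Hence
\[
r(v)=2\sum_{q\mid n}\chi_q(v)\psi(\log q-\tfrac12\log n).
\]
Let $\eta>0$ be a small constant, let $K=\exp(\cL^\eta)$, and put
\[
r^\flat(v)=2\sum_{q\leq T^2/K}\chi_q(v)\psi(\log q-u_0),\qquad u_0=\log(T^2/K^2).
\]
Write $\sigma(v)=(\chi_p(v))_{p\mid n}$. For any $A>0$ we have
\[
r(v)-r^\flat(v)=2\int_{u_0}^{\frac12\log n}\Xi(n,\sigma(v);u)\,du+O_A(\tau(n)\cL^{-A}).
\]
Call $v$ \emph{central} if $n$ has a divisor in $[T^2K^{-3},T^2K]$. If $v$ is not
central, then the integral is absorbed by the error term, by the rapid decay of $\varpi$.
Proposition~\ref{p:r} therefore follows from the two estimates
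\begin{gather}
\cL^\eta\sum_{\substack{v\equiv v_0\,(q_0)\\ v\text{ central}}}
\phi(v/T)\mu^2(n)\,\Xi(n,\sigma(v))=o(T^6),\label{e:central}\\
\sum_{v\equiv v_0\,(q_0)}\phi(v/T)\mu^2(n)r^\flat(v)=(c+o(1))T^6.\label{e:flat}
\end{gather}

\subsection{Central divisors}

Ford \cite[Thm.~1]{Ford} shows that $O(xu^{0.086})$ integers up to $x$ have a divisor
in $(y,y^{1+u}]$, provided that $2y\leq y^{1+u}\leq y^2\leq x$ and $y$ is large. We
apply this with $u\asymp\cL^{\eta-1}$. If $\eta$ is small, then \eqref{e:transfer2}
shows that there are $O(T^6\cL^{-1/50})$ central vectors. By Cauchy's inequality,
\eqref{e:central} will follow for small $\eta$ from
\begin{equation}\label{e:second}
\sum_{v\equiv v_0\,(q_0)}\phi(v/T)\mu^2(n)\,\Xi(n,\sigma(v))^2\ll T^6\cL^{O(\eta)},
\end{equation}
where the constant in the exponent is absolute.

Let $y=\exp(\cL^{1-\eta})$, and write $n=n_1n_2$, where $n_1$ is the $y$-smooth part of
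$n$. The integers whose $y$-smooth part exceeds $T^{1/100}$ have density
$O(\exp(-c\cL^\eta))$ for some $c>0$ \cite[Thm.~07]{HT}. By \eqref{e:transfer2} and
Cauchy's inequality, we may therefore assume that $n_1\leq T^{1/100}$. We have
$\Xi(n,\sigma)\leq\tau(n_2)\Xi(n_1,\sigma)$. Van der Corput's inequality \cite{vdC} gives
\[
\tau(n_2)^2\ll\sum_{d\mid n_2,\ d\leq T^{1/100}}\tau(d)^{O(1)}.
\]
Fix $d$, $n_1$ and the signs at the primes dividing $n_1$. By \eqref{e:signs} and an upper
bound sieve for the other primes $p\leq y$, the number of $v$ is
\[
\ll\frac{T^6\pi(n_1)\pi(d)}{\tau(n_1)\log y},
\]
if the constant $C$ in the definition of $\pi$ is large enough. The sum over $d$ is
$(\cL/\log y)^{O(1)}=\cL^{O(\eta)}$, and Lemma~\ref{l:hooley} now gives \eqref{e:second}.

\subsection{Small divisors}\label{s:small}

We turn to \eqref{e:flat}. Note that $|\chi_p(h)|\leq1$ unless $p\mid e^*(h)$, in which case
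$\chi_p(h)\ll p$. We claim that
\begin{equation}\label{e:dual}
\sum_{0<|h|\leq H}\ \sum_{q\leq R}|\chi_q(h)|\ll(H^6+RH^4)(\log2H)^{O(1)}
\end{equation}
for $H\geq1$.

If $\Delta(h)\neq0$, then the inner sum is $\ll e^*(h)\tau(\Delta(h))^{O(1)}$, and we use
Lemma~\ref{l:E} with H\"older's inequality. If $\Delta(h)=0$, then the inner sum is
$\ll R\,\tau(e_1)^{O(1)}$, where $e_1$ is the product of the primes $p>p_0$ dividing
$e^*(h)$. By \eqref{e:transfer}, the vectors with $\bQ(h)=0$ contribute $O(RH^{3+\ve})$. For
the others,
\[
s^2Q_1(h)+2stQ_2(h)+t^2Q_3(h)=a(t_0s-s_0t)^2,
\]
with $\gcd(s_0,t_0)=1$. Suppose that $p\mid e_1$ and $p\nmid a$. Then the member of the
pencil that vanishes on $L_h$ modulo $p$ is $(s_0:t_0)$, so that $p\mid f(s_0,t_0)$. Thus
$e_1$ divides the non-zero integer $af(s_0,t_0)$. By \cite{vdC}, the sum of any fixed power
of $\tau(af(s_0,t_0))$ over $|a|(s_0^2+t_0^2)\ll H^2$ is $\ll H^2(\log2H)^{O(1)}$. Another
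appeal to \eqref{e:transfer} proves \eqref{e:dual}.

Now insert $\mu^2(n)=\sum_{d^2\mid n}\mu(d)$ in \eqref{e:flat}. By \eqref{e:transfer2}, only
$O(T^6\cL^{-A/4})$ vectors have a term with $d>\cL^A$. Since
$r^\flat(v)\ll e^*(v)\tau(n)^{O(1)}$, H\"older's inequality and Lemma~\ref{l:E} show that
these terms contribute $o(T^6)$ if $A$ is a large constant.

For $d\leq\cL^A$, write $q=q_1q_2$ with $q_1\mid d$ and $\gcd(q_2,d)=1$. The factor
$\chi_{q_1}(v)$ and the conditions $v\equiv v_0\ (q_0)$ and $d^2\mid n$ define a function of
size $\cL^{O(1)}$ and period $M=q_0d^2$. We apply Poisson summation modulo $Mq_2$, using
Lemma~\ref{l:fourier}. The non-zero frequencies with $q_2\sim R$ contribute
\[
\ll\cL^{O(1)}\frac{T^6}{R^3}\sum_{h\neq0}\Big(1+\frac{T|h|}{MR}\Big)^{-10}
\sum_{q_2\leq R}|\chi_{q_2}(h)|\ll\cL^{O(1)}(R^3+T^2R^2),
\]
by \eqref{e:dual}. As $R\ll T^2/K$, their total is $\ll T^6K^{-2}\cL^{O(1)}=o(T^6)$.

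By \eqref{e:means}, the sum of the zero frequencies over $d$ and $q$ converges absolutely.
Dominated convergence therefore gives \eqref{e:flat}, with
\[
c=\frac2{q_0^6}\int_{\RR^6}\phi(v)\,dv\prod_{p\notin S}
\int_{p^2\nmid\Delta(v)}(1+\chi_p(v))\,dv.
\]
Each factor in the product is $1+O(p^{-2})$, and $p_0$ is large. So $c>0$, and
Proposition~\ref{p:r} is proved.

\subsection{From conics to points}\label{s:points}

Let $N_v(B)$ be the number of rational points of height at most $B$ on $C_v$. Let
$\tau_G(v)$ be the number of square-free divisors of $\Delta(v)$ that do not exceed $G$. We
need the following upper bounds, which are proved independently in \S\ref{s:upper}.

\begin{proposition}\label{p:upper}
For $B,T,G\geq1$ we have
\[
\sum_{\substack{|v|\leq T\text{ primitive}\\ \Delta(v)\neq0}}N_v(B)\ll T^6+BT^3,\qquad
\sum_{v\equiv v_0\,(q_0)}\phi(v/T)r(v)\tau_G(v)\ll T^6(\log2G)^{O(1)}.
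\]
\end{proposition}

For $x\in X(\QQ)$, let $\lambda_1\leq\lambda_2\leq\lambda_3$ be the successive minima of
$\Lambda_x$, and let $v_1$ be a shortest vector. We say that $x$ has \emph{type} II if it
lies on a $\QQ$-line contained in $C_{v_1}$, and \emph{type} I otherwise. A singular conic
without a $\QQ$-line has only one rational point. So for $T_1\ll B^{1/3}$,
Proposition~\ref{p:upper} gives
\begin{equation}\label{e:typeI}
\#\{x\text{ of type I}:H(x)\leq B,\ \lambda_1\leq T_1\}\ll BT_1^3.
\end{equation}
For type II we have $v_1\in W\cap\ZZ^6\subset\Lambda_x$, whence
$\det(W\cap\ZZ^6)\gg\lambda_1^2$. Lemma~\ref{l:lines} gives
\begin{equation}\label{e:typeII}
\#\{x\text{ of type II}:H(x)\leq B,\ \lambda_1\sim T_1\}\ll T_1^4(1+B^2/T_1^4)\ll B^2.
\end{equation}

\begin{lemma}\label{l:flags}
Let $G\gg1$ and $B=T^3/G$. There are $O(T^6G^{-1}\log(2+G))$ pairs $(v,x)$ such that
$v\in\Lambda_x$ is primitive, $|v|\leq T$, $\Delta(v)\neq0$ and $H(x)\sim B$.
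\end{lemma}

\begin{proof}
A point $x$ occurs in $O(T^3/B+T^2/\lambda_1^2)$ pairs. By \eqref{e:typeI}, the points of
type I contribute $O(BT^3+B^{4/3}T^2)$, which is acceptable.

Now let $x$ have type II. If $\lambda_3\leq T$, then $x$ occurs in $O(T^3/B)$ pairs and
$\lambda_1\gg T/G$. By \eqref{e:typeII} these points contribute $O(BT^3\log(2+G))$.

Suppose finally that $\lambda_3>T$. Since $\Delta(v_1)=0$, the point occurs only if the
vectors of $\Lambda_x$ of length at most $T$ span a plane on which $\Delta$ is not identically
zero. Let $\lambda_1\sim T_1$ and $\lambda_2\sim\rho T_1$, with $T_1$ and $\rho$ dyadic. Then
$x$ occurs in $O(T^2/(\rho T_1^2))$ pairs. The plane differs from $W$, so
$\det(W\cap\ZZ^6)\gg T_1T$. By Lemma~\ref{l:lines} the contribution is
\[
\ll T_1^4\Big(1+\frac{B^2}{T_1^2T^2}\Big)\frac{T^2}{\rho T_1^2}=\frac{T^2T_1^2+B^2}{\rho}.
\]
Summed over $\rho\geq(B^{1/3}/T_1)^{1/4}$ and over $T_1$, this is $O(T^2B^{2/3}+B^2)$. For
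smaller $\rho$ we use that the plane contains a primitive $v'$ with $\Delta(v')\neq0$ and
$|v'|\ll\rho T_1\ll B^{1/3}$. By Proposition~\ref{p:upper} there are $O(B\rho^3T_1^3)$ such
points $x$. They contribute $O(BT^2T_1\rho^2)$, which sums to $O(B^{4/3}T^2)$.
\end{proof}

Suppose that $r(v)>0$. For each $p\mid n$, the form $\Phi_v$ on $M_v/pM_v$ is a product of two
independent linear forms. Choosing one of them for each $p$, and taking the common kernel, gives
$r(v)$ sublattices $M\subset M_v$ of index $n$. This is the construction from the classical
lattice proof of Legendre's theorem. On $M$ the form $\Phi_v/n$ is integral and isotropic, and has
bounded determinant. For the norm $\|\xi\|=|\xi|/T^3$, the lattice $M$ has covolume $\asymp1$ and the
eigenvalues of $\Phi_v/n$ have absolute value $\asymp1$.

There are finitely many isometry classes of such forms. So we may identify $M$, up to bounded
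index, with the lattice of integral binary quadratic forms, with $\Phi_v/n$ a bounded multiple of
the discriminant. The norm is then comparable to the translate of a fixed norm by an element of the
standard fundamental domain for $\mathrm{SL}_2(\ZZ)$. If $M$ has no non-zero isotropic vector with
$\|\xi\|<\delta$, this element lies in a compact set depending on $\delta$. In that case weak
approximation on $\PP^1$ provides an isotropic $\xi\in M$ with $\|\xi\|\ll_\delta1$ that defines a
point of $U$.

Let $\xi\in M$ be isotropic, and write $\xi=g\xi_0$ with $\xi_0$ primitive in $M_v$. For each
$p\mid n$ the vector $\xi_0$ lies on exactly one of the two lines modulo $p$, because
$p\,\|\,\Delta(v)$. If $p\nmid g$, this must be the line chosen for $M$. Hence, given $v$ and $\xi_0$,
\begin{equation}\label{e:classes}
\#\{M: g\xi_0\in M\text{ for some }1\leq g\leq G\}\leq\tau_G(v).
\end{equation}

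By Proposition~\ref{p:r} there are $\gg T^6$ pairs $(v,M)$. We discard a small proportion of them in
three steps.

First we discard those $v$ with $\tau_G(v)>AG^{1/2}$ for some $G\geq1$. By
Proposition~\ref{p:upper}, applied to dyadic $G$, this removes $O(T^6/A)$ pairs. We fix a large $A$.

Secondly we discard those $M$ that contain a non-zero isotropic vector with $\|\xi\|<\delta$. The
corresponding point has height $\asymp T^3/G$ for some dyadic $G\gg1/\delta$. By
Lemma~\ref{l:flags} and \eqref{e:classes}, this removes
\[
\ll\sum_{G\gg1/\delta}AG^{1/2}\cdot T^6G^{-1}\log(2+G)\ll A\delta^{1/3}T^6
\]
pairs. We fix a small $\delta$. Each remaining pair now yields a point $x\in C_v(\QQ)\cap U$ with
$H(x)\ll T^3$.

Thirdly, the same calculation allows us to discard the pairs for which $H(x)<T^3/G_0$, where $G_0$ is
a large constant. By \eqref{e:classes}, we are left with $\gg T^6$ distinct pairs $(v,x)$ such that
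$x\in U$, $H(x)\asymp T^3$, $v\in\Lambda_x$ and $|v|\asymp T$.

These points $x$ lie outside $Z'$, so they have type I. By \eqref{e:typeI}, those with
$\lambda_1\leq\delta'T$ account for
\[
\ll\sum_{T_1\leq\delta'T\text{ dyadic}}T^3T_1^3\cdot T^2/T_1^2\ll\delta'T^6
\]
pairs. We fix a small $\delta'$. Each of the other points occurs in $O(1)$ pairs. Thus there are
$\gg T^6$ points of height $O(T^3)$ outside $Z'$. Taking $T$ to be a small multiple of $B^{1/3}$
proves the lower bound in Theorem~\ref{t:main}.

\section{The upper bound}\label{s:upper}

Every point outside $Z$ has type I, and $\lambda_1\ll H(x)^{1/3}$ by Minkowski's theorem. So the
upper bound in Theorem~\ref{t:main} follows from \eqref{e:typeI}, and it remains to prove
Proposition~\ref{p:upper}. We may restrict to primitive $v$ with $|v|\sim T$ and $\Delta(v)\neq0$,
where $T$ is large.

\subsection{Counting points on the fibres}

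In the notation of \eqref{e:eigen}, the real zeros of $\Phi_v$ of length at most $B$ satisfy
$|\mu_1y_1^2\pm\mu_2y_2^2|\leq\mu_3B^2$ in suitable orthonormal coordinates. They therefore lie in two
symmetric convex bodies of volume $O(B^3\mu_3^{1/2})$. The determinant of $\Phi_v|_{M_v}$ has absolute
value $\asymp(\det M_v)^2T^{-6}\mu_2\mu_3$. Let $C(v)$ be the factor $C_\Phi$ for this form.
Lemma~\ref{l:conic}, together with \eqref{e:covol} and \eqref{e:eigen}, gives
\begin{equation}\label{e:fibre}
N_v(B)\ll C(v)\Big(1+\frac B{T^3}E(v)\Omega(v)\Big),\qquad
\Omega(v)=\frac{T\,D(v)^{1/2}}{(|\bQ(v)|\,|\Delta(v)|)^{1/6}}.
\end{equation}
Note that $E(v),\Omega(v)\gg1$. Since $D_\Phi^3\mid\delta^2$, the lemma also gives
\begin{equation}\label{e:crude}
N_v(B)\ll T^\ve\big(1+B(\det M_v)^{-1/3}\big).
\end{equation}

By Lemma~\ref{l:E} there are $O(T^{3+\ve})$ vectors with $E(v)>T$. Their contribution is acceptable, by
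\eqref{e:crude} and the second estimate in \eqref{e:covol}.

The quantity $\Omega$ depends only on $\bm=\bQ(v)$. If $\bm$ is a multiple of the primitive vector
$\bm_0$, then $\Omega^6=T^6/(|\bm_0|\,|\operatorname{disc}\bm_0|)$. There are $O(H^{1+\ve})$ vectors
$|\bm_0|\sim H$ with a given discriminant. Hence
\[
\sum_{|\bm|\ll T^2}\Omega^4\ll T^6\sum_{|\bm_0|\ll T^2}|\bm_0|^{-5/3}
|\operatorname{disc}\bm_0|^{-2/3}\ll T^{6+\ve},
\]
where the sums are over non-zero discriminants. By \eqref{e:transfer}, there are $O(T^{6+\ve}R^{-2})$
vectors with $\Omega(v)>R$. So the number of vectors with $E(v)\sim R\leq 2T$ and $\Omega(v)\sim R'$ is
\[
\ll T^{6+\ve}\min\{R^{-3},R'^{-2}\}\leq T^{6+\ve}(RR')^{-6/5}.
\]
As $C(v)\ll T^\ve$, we may assume from now on that
\begin{equation}\label{e:tame}
E(v)\Omega(v)\leq T^\eta,
\end{equation}
for any fixed $\eta>0$.

\subsection{Reduction to a divisor sum}

For $p^\nu\,\|\,\Delta(v)$ with $\nu\geq1$, define
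\[
g_p(v)=\begin{cases}1+\chi_p(v)&\text{if $\nu=1$ and $p>p_0$},\\
(\nu+1)p^{k+m/2}&\text{otherwise},\end{cases}
\]
where $p^k\,\|\,e(v)$ and $p^m\,\|\,D(v)$. Let $g(v)$ be the product of these factors, and put
$\kappa(v)=|\Delta(v)|/T^4$. Since $|\bQ(v)|^2\gg|\Delta(v)|$, it follows from \eqref{e:fibre} that
\begin{equation}\label{e:fibre2}
N_v(B)\ll g(v)\vartheta(v)^{-1}\kappa(v)^{-1/4}(1+B/T^3).
\end{equation}

Let $z=T^{1/100}$. Call a primitive $v$ \emph{ordinary} if $\Delta(v)\ne0$ and both the square-full part
and the $(\log T)^3$-smooth part of $\Delta(v)$ are at most $z$. The integers up to $O(T^4)$ that fail
one of these conditions have density $O(z^{-1/4})$. By \eqref{e:transfer2}, there are $O(T^6z^{-1/16})$
vectors that are not ordinary. They are negligible in both parts of Proposition~\ref{p:upper}, provided
that $\eta$ in \eqref{e:tame} is small enough.

\begin{proposition}\label{p:sieve}
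Let $\mathcal B$ be a cube of side $T^{1/2}$ in the region $|v|\ll T$. For $G\geq1$ we have
\[
\sum_{v\in\mathcal B\text{ ordinary}}g(v)\tau_G(v)\ll\operatorname{vol}(\mathcal B)(\log2G)^{O(1)}.
\]
\end{proposition}

Since $r(v)\ll g(v)$, this gives the second part of Proposition~\ref{p:upper}. For the first part,
\eqref{e:tame} implies that $\vartheta\gg T^{-\eta}$ and $\kappa\gg T^{-6\eta}$. So $\vartheta$ and
$\kappa$ vary by bounded factors on any cube $\mathcal B$ that contains a relevant vector. By
\eqref{e:fibre2} and Proposition~\ref{p:sieve} with $G=1$, the remaining contribution is
\[
\ll(1+B/T^3)\int_{|v|\asymp T}\vartheta(v)^{-1}\kappa(v)^{-1/4}dv.
\]
Since $Y$ is smooth of codimension $4$, the function $\vartheta^{-3}$ has bounded mean. Letting
$T\to\infty$ in \eqref{e:transfer} shows that the set where $\kappa<\epsilon$ has relative measure
$O(\epsilon^{1/2})$, so $\kappa^{-3/8}$ also has bounded mean. By H\"older's inequality the integral is
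$O(T^6)$, as required.

\subsection{The sieve}

It remains to prove Proposition~\ref{p:sieve}. We adapt the argument of Shiu \cite{Shiu}. Let $b$ be the
multiplicative function such that $b(p^\nu)$ is the integral of $g_p$ over the primitive $v\in\ZZ_p^6$
with $p^\nu\,\|\,\Delta(v)$. We claim that
\begin{equation}\label{e:masses}
b(p)=p^{-1}+O(p^{-3/2}),\qquad\sum_{\nu\geq2}b(p^\nu)\ll p^{-11/10}.
\end{equation}
The first estimate is \eqref{e:signs}. For the second, let $\mathfrak v$ be the volume of the set with
given $\nu\geq2$, $k$ and $m$. Since $Y$ is smooth, $\mathfrak v\ll p^{-4k}$. Letting $T\to\infty$ in
\eqref{e:transfer} and \eqref{e:transfer2} gives $\mathfrak v\ll p^{-3m/2}$ and
$\mathfrak v\ll p^{-\nu/4}$. Lemma~\ref{l:geometry} gives $\mathfrak v\ll p^{-2}$ in all cases, and
$\mathfrak v\ll p^{-3}$ if $k+m>0$. The terms with $k=m=0$ are therefore acceptable. For the others,
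\[
\mathfrak v\ll(p^{-4k})^{0.27}(p^{-3m/2})^{0.35}(p^{-3})^{0.37}(p^{-\nu/4})^{0.01},
\]
and the sum of $(\nu+1)p^{k+m/2}\mathfrak v$ is $O(p^{-11/10})$. This proves \eqref{e:masses}.

We have $\tau_G(v)\leq\prod_{p\mid\Delta(v),\,p\leq G}2$. Let $g'_p$ and $b'(p^\nu)$ be obtained from
$g_p$ and $b(p^\nu)$ by inserting a factor $2$ when $p\leq G$.

For an ordinary $v$, let $d_1\leq z$ be the square-full part of $\Delta(v)$. List the other prime factors
in increasing order, and let $d_2$ be the longest initial product not exceeding $z^2$. If every remaining
prime exceeds $z$, put $j=1$. Otherwise the least remaining prime $p'$ is at most $z$. Then $d_2>z$, and so
$p'>(\log T)^3$. In this case we define $j\geq2$ by $z^{1/j}<p'\leq z^{1/(j-1)}$.

In either case, with $d=d_1d_2$, the quotient $\Delta(v)/d$ is square-free and all its prime factors exceed
$z^{1/j}$. There are $O(j)$ of them, so
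\[
g(v)\tau_G(v)\leq A^j\prod_{p\mid d}g'_p(v)
\]
for a constant $A$. The product, and the condition that $d$ is a unitary divisor of $\Delta(v)$, depend only
on $v$ modulo a bounded multiple of $d^2\leq z^6$. In each residue class we apply an upper bound sieve to the
primes $p_0<p\leq z^{1/j}$ not dividing $d$. This bounds the sum in Proposition~\ref{p:sieve} by
\[
\ll\operatorname{vol}(\mathcal B)\sum_j\frac{jA^j}{\log z}\sum_{d_1,d_2}\frac{d}{\varphi(d)}\,b'(d).
\]

The sum over $d_1$ is $O(1)$, by \eqref{e:masses}. When $j=1$, the sum over $d_2$ is
$\ll(\log z)(\log2G)^{O(1)}$. When $j\geq2$, we have $d_2>z$ and $P(d_2)\leq z^{1/(j-1)}$. We insert the
factor $(d_2/z)^{\varsigma}$, where $\varsigma=A'j/\log z$ and $A'$ is a constant. Then
$p^\varsigma\leq e^{2A'}$ for all $p\mid d_2$, and $\sum_{p\leq z^{1/(j-1)}}(p^\varsigma-1)/p\ll_{A'}1$. So the
sum over $d_2$ is
\[
\ll_{A'}e^{-A'j}(\log z)(\log2G)^{O(1)}.
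\]
If $A'$ is large in terms of $A$, the sum over $j$ converges. This proves Proposition~\ref{p:sieve}, and with it
Theorem~\ref{t:main}.

\end{document}
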